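\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\img}[1]{\operatorname{IMG}(#1)}
\newcommand{\St}{\operatorname{St}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\sph}{\widehat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\RR}{\mathcal R}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\begin{document}
\title{Iterated Monodromy Groups up to Isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the kneading sequence of a post-critically finite quadratic polynomial is a complete invariant of its iterated monodromy group, viewed as an abstract group. We extend this rigidity to polynomials of all degrees and, up to the exchange of $A\circ B$ with $B\circ A$, to rational maps.

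Along the way we show that the iterated monodromy group of a post-critically finite rational map is either virtually abelian or weakly branch.
\end{abstract}
\maketitle

\section{Introduction}
Bartholdi and Nekrashevych \cite{BN} showed that the iterated monodromy group of a post-critically finite quadratic polynomial is generated by an automaton that can be read off the kneading sequence. Polynomials with the same kneading sequence therefore have isomorphic groups.

In this paper we prove the converse, and deduce it from a rigidity theorem for rational maps. Call two maps \emph{equivalent} if their groups become the same group of tree automorphisms for suitable choices of connecting paths. Equivalent maps are topologically conjugate on their Julia sets. Call a map \emph{exceptional} if its orbifold is Euclidean; these are the power, Chebyshev and Latt\`es maps, and their groups are virtually abelian. For post-critically finite maps $f$ and $g$ we show the following.
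\begin{itemize}
\item If $f$ and $g$ are quadratic polynomials, then $\img f\cong\img g$ if and only if they have the same kneading sequence (Theorem~\ref{th:quadratic}).
\item If $f$ is a non-exceptional polynomial of any degree, then $\img f\cong\img g$ if and only if an iterate of $f$ is equivalent to an iterate of $g$ (Theorem~\ref{th:poly}).
\item If $f$ is any non-exceptional rational map and $\img f\cong\img g$, then an iterate of $f$ factors as $A\circ B$ in such a way that $B\circ A$ is equivalent to an iterate of $g$ (Theorem~\ref{th:rational}).
\item The group of every non-exceptional rational map is weakly branch (Theorem~\ref{th:branch}).
\end{itemize}
One might expect the second statement to hold for all non-exceptional rational maps. It does not: in \S\ref{ss:example} we give two maps of degree $16$ with isomorphic groups and no topologically conjugate iterates. The same example shows that the condition in the third statement is not sufficient. Thus we obtain a complete classification for polynomials, and a necessary condition for rational maps.

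It is well known that $\img f$ \emph{together with its self-similar action} determines the dynamics on the Julia set \cite{N05}. Here only the abstract group is given. The closest earlier result that we know is Nekrashevych's classification up to isomorphism of a family of $3$-generated groups containing $\img{z^2+i}$ \cite{N07}. It rests on the rigidity of weakly branch groups \cite{LN}, which is also our starting point, in the form of Rubin's theorem. We also recall seeing, in expository work of Nekrashevych (cf.\ \cite{N11}), the assertion that quadratic polynomials with isomorphic groups have homeomorphic Julia sets; we have not been able to check its exact form, and do not use it. In contrast with our results, the profinite closure of the group of a quadratic polynomial depends only on the period and pre-period of the critical point \cite{Pink}.

Weak branchness was proved for quadratic polynomials in \cite{BN}, and for individual maps elsewhere, for example in \cite{HM}. For the profinite groups of unicritical polynomials, and of polynomials with wandering critical points, see \cite{AH} and \cite{Zhu}. Our use of the Riemann--Hurwitz formula is in the spirit of Pakovich's work on decompositions of iterates \cite{Pak}, and Corollary~\ref{cor:partitions} is a post-critically finite analogue of a theorem of Zieve and M\"uller on polynomials \cite{ZM}. The length--area argument of \S\ref{ss:iso}, in which whole faces of a graph carry weights, adapts Schramm's transboundary extremal length \cite{Sch}.

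We recall the background in \S\ref{ss:img} and prove weak branchness in \S\ref{ss:branch}. In \S\ref{ss:iso} we show that an isomorphism has only finitely many ``restrictions'' to subtrees, up to inner automorphisms. This is applied to rational maps and polynomials in \S\ref{ss:rational}, and to kneading sequences in \S\ref{ss:kneading}.

\subsection{Notation}
The maps $f$ and $g$ are always post-critically finite rational maps of degree at least $2$, and $f^n$ is the $n$th iterate. Groups act on the left. For a group $G$ acting on the tree of words $X^*$, we write $G_v$ for the stabilizer of a vertex, $\St(n)$ for that of the level $X^n$, and $K_v$ for the subgroup acting trivially on $vX^*$. The boundary $X^\omega$ consists of \emph{rays}, and the sets $vX^\omega$ are \emph{cylinders}. A bar denotes closure in the automorphism group of the tree. The letter $C$ stands for constants that do not depend on the level under consideration.

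\section{Orbifolds and self-similar groups}\label{ss:img}
The material of this section is standard; see \cite{Mil,N05}.

\subsection{Orbifolds}
Let $f$ have degree $d$, post-critical set $P=P_f$ and Julia set $J_f$. Let $\nu(z)$ be the least common multiple of the local degrees $\deg_yf^n$ over all $n$ and all $y\in f^{-n}(z)$. Then $\nu(z)>1$ exactly on $P$, and $\nu(z)=\infty$ exactly on the cycles that contain a critical point. The number $\nu(y)\deg_yf$ divides $\nu(f(y))$, where every positive integer is deemed to divide $\infty$.

The Euler characteristic $\chi=2-\sum_{p\in P}(1-1/\nu(p))$ is at most $0$, and $f$ is \emph{exceptional} if $\chi=0$. Otherwise $f$ is not an orbifold covering, since that would give $\chi=d\chi$. So there is then a point $y$ for which $\nu(y)\deg_yf$ is a finite proper divisor of $\nu(f(y))$. In this case the orbifold has a universal covering $\pi:\D\to\sph\setminus\nu^{-1}(\infty)$, whose deck group $\Gamma$ is a Fuchsian group of finite covolume.

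\subsection{Iterated monodromy groups}
Choose a basepoint $t\notin P$, an alphabet $X$ of $d$ letters, and connecting paths from $t$ to its preimages. These give bijections $\Lambda:X^n\to f^{-n}(t)$, and an action of $\pi_1(\sph\setminus P,t)$ on $X^*$ whose image is $G=\img f$. Note that $\img{f^n}\cong\img f$. Restrictions are defined by $s(vw)=s(v)\,s|_v(w)$, and belong to $G$. If $s\in G_v$, then $s|_v$ is represented by the lift at $\Lambda(v)$ of a loop representing $s$.

The group $G$ is level-transitive and \emph{recurrent}: the homomorphism $G_v\to G$, $s\mapsto s|_v$, is onto. Its kernel is $K_v$. For a subgroup $N\le G$ we put
\[N|_v=\{s|_v:s\in N\cap G_v\}.\]

An element $a\in G$ is \emph{peripheral at $p\in P$} if it is conjugate to a small positive loop around $p$. The cycles of $a$ on $X^n$ correspond to the points $y\in f^{-n}(p)$. The cycle of $y$ has length $e=\deg_yf^n$. For $v$ in this cycle, $a^e|_v$ is peripheral at $y$ if $y\in P$, and is trivial otherwise. Hence $a$ has order $\nu(p)$, and $G$ is a quotient of the orbifold fundamental group. In particular, $G$ is virtually abelian if $f$ is exceptional.

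\begin{defi}
The maps $f$ and $g$ are \emph{equivalent} if they have the same degree and, for suitable connecting paths, $\img f$ and $\img g$ are the same group of automorphisms of $X^*$.
\end{defi}

By \cite[Theorem 6.4.4]{N05}, the uniform limit $\ldots x_2x_1\mapsto\lim\Lambda(x_m\ldots x_1)$ identifies the limit space of $G$ with $J_f$, and the shift with $f$. So if $f$ and $g$ are equivalent, there is a homeomorphism $h:J_f\to J_g$ with $h\circ f=g\circ h$. For words $u_m$ whose lengths tend to infinity, it satisfies
\begin{equation}\label{eq:coding}
\Lambda_f(u_m)\to z\quad\Longrightarrow\quad\Lambda_g(u_m)\to h(z).
\end{equation}

\subsection{Invariant partitions}
A $G$-invariant partition of $X^\omega$ into clopen sets is a system of blocks on some level $X^n$. By L\"uroth's theorem it corresponds to a factorization $f^n=A\circ B$ into rational maps, the parts being the points of $A^{-1}(t)$. We write $\PP_n$ for the partition into the cylinders of level $n$.

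\subsection{Rubin's theorem}
An action on a Cantor set is \emph{locally dense} if, for every open set $U$ and every $\xi\in U$, the closure of the orbit of $\xi$ under the elements acting trivially outside $U$ is a neighbourhood of $\xi$.

\begin{theorem}[\cite{Rub}; see also \cite{BEM}]\label{th:rubin}
Two faithful locally dense actions of a group on Cantor sets are conjugate by a homeomorphism.
\end{theorem}

\section{Weak branchness}\label{ss:branch}
In this section $f$ is non-exceptional and $G=\img f$.

\subsection{A peripheral element}
\begin{lemma}\label{lem:b}
There are a periodic point $p\in P$, an element $a$ peripheral at $p$, and a power $b\ne1$ of $a$ that belongs to $K_u$ for some word $u$. If a subgroup $Z\le G$ centralizes $b$, then there are arbitrarily long words $v$ for which $Z|_v$ is not level-transitive.
\end{lemma}
\begin{proof}
Take $y$ such that $\nu(y)\deg_yf$ is a finite proper divisor of $\nu(f(y))$, and take $n\ge1$ such that $p=f^n(y)$ is periodic. Then $m=\nu(y)\deg_yf^n$ is a finite proper divisor of $\nu(p)$. So $b=a^m$ is non-trivial, and acts trivially below every vertex $u$ of the cycle of $y$.

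Now let $n$ be any multiple of the period of $p$. Let $v\in X^n$ lie in the cycle that corresponds to $p\in f^{-n}(p)$, and let $e$ be its length. Then $b^e|_v$ is conjugate to $b$ and commutes with $Z|_v$. But an automorphism that is trivial on a subtree and commutes with a level-transitive group is trivial.
\end{proof}

We fix $p,a,b,u$ for the rest of the section.

\subsection{Stable subgroups}
Call a normal subgroup $S$ of finite index in $G$ \emph{stable} if it is level-transitive and contains every $K_v$. For example, $G$ is stable.

\begin{lemma}\label{lem:stable}
If $S$ is normal of finite index in $G$, then $S|_v$ is stable for all sufficiently long $v$.
\end{lemma}
\begin{proof}
By recurrence, $S|_v$ is normal and depends only on $|v|$. We have
\[[G:S|_v]=[G_v:(S\cap G_v)K_v]\le[G_v:S\cap G_v]\le[G:S],\]
with equality throughout only if $K_v\le S$ and $S$ is transitive on the level of $v$. Since $(S|_v)|_w=S|_{vw}$, the index of $S|_v$ is non-increasing in $|v|$. Once it has become constant, equality holds with $S|_v$ in place of $S$, for every word.
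\end{proof}

\begin{lemma}\label{lem:RH}
Let $S$ be stable and let $c$ generate $\langle a\rangle\cap S$. There is a constant $C_1$ such that, for every $n$ and every $S$-invariant partition of $X^n$ into blocks of size $\beta$,
\[\sum_O(e(O)-1)\le C_1\beta.\]
Here $O$ runs over the cycles of $c$ on $X^n$, and $e(O)$ is the number of vertices that $O$ has in each block it meets.
\end{lemma}
\begin{proof}
The transitive $G$-set $G/S\times X^n$ defines a compact Riemann surface $\Sigma_n$, which covers the domain of $f^n$ with degree $[G:S]$. Since $S$ contains all the $K_v$, this covering is unramified outside $P$. The genus of $\Sigma_n$ is therefore bounded.

The $G$-translates of the blocks in $\{S\}\times X^n$ partition $G/S\times X^n$. They define a holomorphic map of degree $\beta$ from $\Sigma_n$ to another surface. By the Riemann--Hurwitz formula, its total ramification is at most $2\operatorname{genus}(\Sigma_n)+2\beta$. Each $O$ is the trace on $\{S\}\times X^n$ of a cycle of $a$, and so gives a point of $\Sigma_n$ at which the local degree is $e(O)$.
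\end{proof}

\begin{proposition}\label{prop:classes}
Let $S$ be stable, and let $X^\omega$ be partitioned into closed classes that are permuted by $\overline S$. Then the classes are all open or all finite.
\end{proposition}
\begin{proof}
The compact group $\overline S$ acts transitively on $X^\omega$, so its orbit maps are open and all classes are isometric. Suppose that the classes are not open. Call the set of prefixes of length $j$ of a class its \emph{$j$-shadow}. Grouping the classes by their $j$-shadows gives an $S$-invariant clopen partition with, say, $q_j$ parts. These partitions refine one another, and $q_j\to\infty$, since otherwise the parts would eventually be the classes. We first show:

\smallskip
$(*)$ \emph{If $b'$ is a power of $a$, no class contains both a ray near which $b'$ is trivial and a ray moved by $b'$.}
\smallskip

Suppose that some class does. Its $k$-shadow then contains, for some $k$, vertices $v,w$ with $b'\in K_v$ and $b'(w)\ne w$. Since $S$ is stable, $b'=c^m$ with $c$ as in Lemma~\ref{lem:RH}, and we may assume $m>0$. For $j\ge k$, view the $j$th partition as a system of blocks of size $\beta$ on a deep level. Exactly $q_j/q_k$ of the blocks have the $k$-shadow of our class. Each of them contains a vertex below $v$, and so is fixed by $b'$. Each also has at least $\beta/d^k$ vertices below $w$, because its stabilizer in $S$ is transitive on it.

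A cycle $O$ of $c$ through one of the latter vertices meets at most $m$ blocks and has $e(O)\ge2$. Hence $e(O)-1\ge|O|/2m$, and Lemma~\ref{lem:RH} gives
\[\frac{q_j}{q_k}\cdot\frac{\beta}{2md^k}\le C_1\beta.\]
This is absurd for large $j$, and $(*)$ is proved.

The cycles of $a$ through the prefixes of a ray $\xi$ determine a backward orbit $p=y_0,y_1,y_2,\dots$ of $f$. Let $\ell(\xi)=\lim\deg_{y_n}f^n$ be the length of the $a$-orbit of $\xi$. If some $y_n$ lies outside $P$, then $\ell$ is finite and constant near $\xi$, and $a^{\ell(\xi)}$ is trivial near $\xi$. The only backward orbit that stays in $P$ is the periodic one.

\smallskip\emph{The case $\nu(p)<\infty$.} The periodic backward orbit contains no critical point, so it corresponds to a single ray $\zeta$. Every other ray is of one of two kinds: either $b$ is trivial near it, or $b$ moves it. Both conditions are open. Both kinds accumulate at $\zeta$, since $b$ has restrictions conjugate to $b$ arbitrarily far along $\zeta$.

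Suppose that the class of $\zeta$ contains a ray $\eta\ne\zeta$. We can choose $s\in\overline S$ so that $s(\zeta)$ is of the kind opposite to that of $\eta$, and so close to the identity that $s(\eta)$ is of the same kind as $\eta$. This contradicts $(*)$. So the classes are points.

\smallskip\emph{The case $\nu(p)=\infty$.} Now $\ell=\infty$ along the periodic backward orbit. By $(*)$, $\ell$ is constant on classes. Let $r$ be the period of $p$, and put $\delta=\deg_pf^r\ge2$. If $y_i$ is the last periodic point of the backward orbit of $\xi$, then $y_{i+|P|}\notin P$, and so $i=r\log_\delta\ell(\xi)+O(1)$. Hence there is $C_0$ with the following property. For finite $m$ and $n\ge r\log_\delta m+C_0$, the set $D_m=\ell^{-1}(m)$ is a union of cylinders of level $n$, and these form at most $d^{\,n-r\log_\delta m+C_0}$ cycles of $a$.

The function $\ell$ takes a finite value $m_0$ below $u$. Restricting along the periodic orbit, we see that it takes all the values $m_0\delta^h$, $h\ge0$. Fix an integer $L\ge C_1+1$, and consider the $L$ sets $D_m$ with $m=m_0\delta^{h+1},\dots,m_0\delta^{h+L}$. They are unions of cylinders of a level $n=rh+O(1)$. On that level each consists of at most $Q$ cycles of $c$, where $Q$ does not depend on $h$.

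The $S$-translates of these sets generate a system of blocks on $X^n$, of size $\beta$ say, and each block is a union of classes. Each of the $L$ sets contains a block, and the cycles meeting that block satisfy $\sum(e(O)-1)\ge\beta-Q$. By Lemma~\ref{lem:RH} we get $L(\beta-Q)\le C_1\beta$, so $\beta\le LQ$. As $h$ is arbitrary, each class has at most $LQ$ points.
\end{proof}

\subsection{Supports}
Call $N\le G$ \emph{locally normal} if it is normalized by a subgroup of finite index. The groups $K_v$ are locally normal, and so are $N|_v$, $N\cap\St(k)$ and $[N,M]$ whenever $N$ and $M$ are. Let $\supp N$ be the set of rays with infinite $N$-orbit.

\begin{lemma}\label{lem:support}
If $N$ is locally normal, then for all sufficiently long $v$ the group $N|_v$ is trivial or level-transitive. Consequently $\supp N$ is clopen, its points have open orbit closures, and $N\cap\St(k)$ acts trivially outside it for large $k$.
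\end{lemma}
\begin{proof}
By Lemma~\ref{lem:stable}, for long $v$ the group $N|_v$ is normalized by a stable subgroup. Apply Proposition~\ref{prop:classes} to the orbit closures of $N|_v$. If they are open, then $N|_{vw}$ is level-transitive for all long $w$. If they are finite then, being isometric, they are uniformly discrete, and $N|_{vw}$ is trivial for all long $w$.
\end{proof}

\begin{lemma}\label{lem:commutator}
If $N$ and $M$ are locally normal, then $\supp[N,M]\supset\supp N\cap\supp M$.
\end{lemma}
\begin{proof}
Otherwise there is a word $v$ such that $N_1=N|_v$ and $M|_v$ are level-transitive and commute, and $N_1$ is normalized by a stable subgroup, hence by $b$. Since $N_1$ commutes with a level-transitive group, we have $N_1\cap K_u=1$, and $N_1\cap G_w\le\St(|w|)$ for every $w$.

Put $Z=N_1\cap\St(|u|)$. Then $[b,Z]\le N_1\cap K_u=1$. But $Z|_w=N_1|_w$ is level-transitive whenever $|w|\ge|u|$. This contradicts Lemma~\ref{lem:b}.
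\end{proof}

\begin{theorem}\label{th:branch}
If $f$ is not exceptional, then the action of $\img f$ on $X^\omega$ is locally dense. In particular, $\img f$ is weakly branch, and it is not virtually abelian.
\end{theorem}
\begin{proof}
The supports of locally normal subgroups form a $G$-invariant family of clopen sets. It is closed under finite intersections: apply Lemma~\ref{lem:commutator} to $N\cap\St(k)$ and $M\cap\St(k)$ with $k$ large. Let $I(\xi)$ be the intersection of the supports that contain $\xi$. The sets $I(\xi)$ are permuted transitively by $\overline G$. If $\eta\in I(\xi)$, then $I(\eta)\subset I(\xi)$, and these isometric compact sets must be equal. So Proposition~\ref{prop:classes} applies to the partition into the sets $I(\xi)$.

These sets are not open. First, $\supp K_u\ne\emptyset$. Otherwise $K_u\cap\St(k)=1$ for some $k\ge|u|$, so that $\St(k)$ centralizes $b$, against Lemmas~\ref{lem:b} and~\ref{lem:stable}. Since $K_{vu}|_v=K_u$, the support of $K_{vu}$ meets $vX^\omega$ without containing it. So no $I(\xi)$ contains a cylinder $vX^\omega$.

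The sets $I(\xi)$ are therefore finite, of equal size. We have $v\xi\in\supp N$ if and only if $\xi\in\supp N|_v$, whence $vI(\xi)\subset I(v\xi)$. Equality must hold. Thus each class lies in a single cylinder of every level, and $I(\xi)=\{\xi\}$.

By compactness, every open $U\ni\xi$ contains a support $\supp N\ni\xi$. For large $k$ the group $N\cap\St(k)$ acts trivially outside $U$, and the closure of its orbit through $\xi$ is open. This is local density. Finally, subgroups of finite index are non-abelian by Lemma~\ref{lem:commutator}.
\end{proof}

\begin{corollary}\label{cor:partitions}
Only finitely many $G$-invariant clopen partitions of $X^\omega$ fail to refine $\PP_1$.
\end{corollary}
\begin{proof}
For $x\in X$, let $R_x$ be the subgroup acting trivially outside $xX^\omega$. Its orbit closures in $xX^\omega$ are open, hence finite in number, and so have uniform measure at least some $\mu>0$. A part that meets $xX^\omega$ and its complement contains a fixed point of $R_x$. It is then $R_x$-invariant, and has measure at least $\mu$. So the partition has at most $1/\mu$ parts. It is determined by the stabilizer of the part containing a given ray, and $G$ has only finitely many subgroups of bounded index.
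\end{proof}

\section{Isomorphisms}\label{ss:iso}
Let $f$ and $g$ be non-exceptional, put $G=\img f$ and $H=\img g$, and let $\alpha:G\to H$ be an isomorphism. By Theorems~\ref{th:rubin} and~\ref{th:branch}, it is induced by a homeomorphism between the boundaries of the two trees, which we use to identify them. We then have two chains of invariant partitions of the same Cantor set: the levels $\PP_k$ of $f$ and the levels $\QQ_n$ of $g$.

Call $(k,n)$ \emph{matched} if $\PP_k=\QQ_n$. In that case let $v$ and $v'$ be vertices of the two trees that define the same part. The formula
\[\alpha_{k,n}(s|_v)=\alpha(s)|_{v'}\qquad(s\in G_v)\]
defines an isomorphism $\alpha_{k,n}:G\to H$. Up to inner automorphisms, it depends neither on $v$ nor on the connecting paths. We shall show that the $\alpha_{k,n}$ fall into finitely many classes.

\subsection{Lifts of paths}
Here $d,\nu,\pi,\Gamma$ refer to $g$, whose basepoint is $t'$. The \emph{size} $|\gamma|$ of a path $\gamma$ in $\sph\setminus P_g$ is the hyperbolic diameter of a lift of $\gamma$ to $\D$. Size is subadditive. For a closed curve we measure one turn; a change of starting point at most doubles the result.

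Removing small invariant discs around the points with $\nu=\infty$ leaves a compact set $E$ with $g^{-1}(E)\subset E$. We take $E$ large enough to contain the finitely many paths chosen below, and hence all their lifts by iterates of $g$.

\begin{lemma}\label{lem:lifts}
For every $L$ there are $C$, $\lambda<1$ and $\theta\le1$ with the following property. If $\gamma$ is a path in $E\setminus P_g$ with $|\gamma|\le L$, then its $g^j$-lifts $\gamma_1,\dots,\gamma_{d^j}$ satisfy
\[\max_i|\gamma_i|\le C\lambda^j,\qquad\sum_i|\gamma_i|^2\le C\theta^j.\]
If $g$ has a periodic critical point, one can take $\theta<1$.
\end{lemma}
\begin{proof}
All such $\gamma$ lift into a fixed hyperbolic ball $W$. Enlarge $E$ so that it contains the projection of the $1$-neighbourhood of $W$. Since $\nu(y)\deg_yg^j$ divides $\nu(g^j(y))$, the branches of $g^{-j}$ lift to holomorphic maps $\psi:\D\to\D$ with $g^j\circ\pi\circ\psi=\pi$. Modulo $\Gamma$ there are $d^j$ of them, say $\psi_1,\dots,\psi_{d^j}$, and
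\[|\gamma_i|\le C\sup_W\|\psi_i'\|,\]
derivatives being measured in the hyperbolic metric. For $j=1$ no branch is an isometry, because $g$ is not an orbifold covering. So Schwarz's lemma and compactness give $\|\psi_i'\|\le\lambda^j$ on $\pi^{-1}(E)$.

The function $\Phi_j=\sum_i\|\psi_i'\|^2$ is $\Gamma$-invariant. Let $m_j$ be its maximum on $\pi^{-1}(E)$; the chain rule gives $m_{i+j}\le m_im_j$. For every holomorphic $\psi:\D\to\D$, the mean value inequality gives $\|\psi'(z)\|^2\le C\int_{B(z,1)}\|\psi'\|^2$. It follows that $\sum_i|\gamma_i|^2\le Cm_j$, and that
\[m_j\le C\int_{E'}\Phi_j=C\area(g^{-j}(E'))\]
for a larger set $E'$ of the same kind as $E$. The orbifold has finite area, so $m_j$ is bounded.

If $g$ has a periodic critical point, the sets $g^{-j}(E')$ decrease to $J_g$. This set is not the whole sphere and $g$ is post-critically finite, so it has zero area (see \cite[Theorem 3.9]{McM}). Thus $m_j\to0$, and by submultiplicativity the decay is exponential.
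\end{proof}

Unless stated otherwise, diameters in $\sph$ are spherical. Fix $\varepsilon>0$ so that every subset of $E$ of diameter at most $\varepsilon$ lies in a disc with the following properties: it contains at most one point of $P_g$, it contains no point with $\nu=\infty$, and its lifts to $\D$ have hyperbolic diameter at most $1$.

\subsection{Faces}
Let $\Delta\subset\sph\setminus P_f$ be a bouquet of smooth simple loops at $t$, with one petal around each point of $P_f$. Choose a map $\varphi:\Delta\to\sph\setminus P_g$ that sends each petal, representing $s\in G$, to a loop at $t'$ representing $\alpha(s)$.

The partition $\QQ_n$ corresponds to a left factor $A_n$ of an iterate of $f$. Put $\Delta_n=A_n^{-1}(\Delta)$. This is a connected graph in the sphere, and its faces are discs. Its vertices correspond $\alpha$-equivariantly to the points of $g^{-n}(t')$, so $\varphi$ lifts to a map
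\[\varphi_n:\Delta_n\to\sph\setminus P_g,\qquad g^n\circ\varphi_n=\varphi\circ A_n.\]
For a face $F$ of $\Delta_n$, let $\partial F$ denote its boundary walk, and call $\varphi_n(\partial F)$ an \emph{$n$-curve}. The $n$-curves are precisely the closed $g^n$-lifts of the $0$-curves. The map $\varphi_n$ need not be injective, nor respect the planar structure. Nevertheless, the planarity of $\Delta_n$ will keep the $n$-curves short.

\begin{lemma}\label{lem:cover}
There is $N$ such that, for all large $n$, the vertices of $\Delta_n$ are covered by $N$ connected subgraphs whose images under $\varphi_n$ have diameter less than $\varepsilon/6$.
\end{lemma}
\begin{proof}
Fix a finite symmetric set $\Sigma$ of loops generating $\pi_1(\sph\setminus P_g,t')$. Call a $g^n$-lift of a product of these loops an \emph{$n$-chain}. Let $c_n$ be the least number such that any two points of $g^{-n}(t')$ are joined by an $n$-chain of size at most $c_n$. We claim that $c_n$ is bounded.

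Fix $x\in g^{-1}(t')$, a path $\ell$ from $t'$ to $x$, and $1$-chains from the points of $g^{-1}(t')$ to $x$. For each $\sigma\in\Sigma$ fix a closed $1$-chain $\sigma^*$ at $x$ that is homotopic to $\ell^{-1}\sigma\ell$ in $\sph\setminus P_g$. This is possible because $\pi_1(\sph\setminus g^{-1}(P_g))\to\pi_1(\sph\setminus P_g)$ is onto.

Take two points of $g^{-n-1}(t')$. Lifts of the fixed $1$-chains, of size at most $C\lambda^n$, join them to points $z,z'\in g^{-n}(x)$. Lifts of $\ell^{-1}$ join $z,z'$ to points of $g^{-n}(t')$, and these are joined by a lift of some $\sigma_1\cdots\sigma_r$ of size at most $c_n$. The lift of $\sigma_1^*\cdots\sigma_r^*$ at $z$ is an $(n+1)$-chain ending at $z'$. In $\D$ it stays within $C\lambda^n$ of the previous chain. Hence $c_{n+1}\le c_n+C\lambda^n$, which proves the claim.

Now fix $m$. Join one point of $g^{-(n-m)}(t')$ to all the others by chains of bounded size, and lift these chains by $g^m$. We obtain $d^m$ connected unions of $n$-chains, of diameter at most $C\lambda^m$, which cover $g^{-n}(t')$. Each $\sigma\in\Sigma$ has the same image in $H$ as the $\varphi$-image of some loop in $\Delta$. So each lift of $\sigma$ may be replaced by a path in $\Delta_n$ with the same endpoints, whose image has size at most $C\lambda^n$. It remains to take $m$ large.
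\end{proof}

\begin{lemma}\label{lem:arcs}
There is $N_0$ with the following property, for every $n$. Among any arcs of the boundary walks of $\Delta_n$ with pairwise disjoint interiors, at most $N_0$ have images of diameter at least $\varepsilon$. Consequently all $n$-curves have size at most $N_0+1$.
\end{lemma}
\begin{proof}
For each single $n$ such a bound follows from uniform continuity. So we may assume that $n$ is large, and the images of the edges are then very small. An arc whose image has diameter at least $\varepsilon$ has three interior vertices whose images are pairwise at least $\varepsilon/3$ apart. It therefore meets three of the subgraphs of Lemma~\ref{lem:cover} that have disjoint images, and that are therefore disjoint.

Suppose that three arcs gave the same triple $T_1,T_2,T_3$ of subgraphs. For each arc, place a new vertex in its face, and join it inside the face to the three vertices chosen on the arc. As the arcs have disjoint interiors, this can be done without crossings. Contracting each $T_i$ to a point would embed $K_{3,3}$ in the sphere. So there are at most $2N^3$ such arcs.

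For the last assertion, cut the curve into successive arcs of diameter $\varepsilon$ and a shorter remainder. Each piece has size at most $1$.
\end{proof}

\begin{lemma}\label{lem:squares}
Suppose that $g$ has a periodic critical point, or that $f$ has none. Then $\sum_F|\varphi_n(\partial F)|^2\le C$, the sum being over the faces of $\Delta_n$.
\end{lemma}
\begin{proof}
If $f$ has no periodic critical point, the $0$-curves represent elements of finite order in $H$. Every $n$-curve is then a lift of one of finitely many paths, and Lemma~\ref{lem:lifts} applies.

Suppose that $g$ has a periodic critical point. Call a curve \emph{large} if its diameter is at least $\varepsilon$. A curve that is not large is a power of a loop around at most one point of $P_g$. So its closed lifts by iterates of $g$ cover it at most $\nu_0$ times, where $\nu_0$ is the greatest finite value of $\nu$.

For an $n$-curve $\gamma$, let $\gamma^{(j)}$ be the $(n-j)$-curve that it covers under $g^j$. Let $j$ be the least index for which $\gamma^{(j)}$ is large, or $j=n$ if there is none. Then $\gamma$ covers $\gamma^{(j)}$ at most $d\nu_0$ times. By Lemma~\ref{lem:arcs}, for each $j$ there are boundedly many possibilities for $\gamma^{(j)}$, all of bounded size. Thus the curves $\gamma$ with a given $j$ are $g^j$-lifts of boundedly many paths of bounded size. By Lemma~\ref{lem:lifts}, the whole sum is at most $C\sum_j\theta^j$ with $\theta<1$.
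\end{proof}

\subsection{Finiteness}
\begin{theorem}\label{th:finite}
As $(k,n)$ runs over the matched pairs, the isomorphisms $\alpha_{k,n}$ fall into finitely many classes modulo inner automorphisms.
\end{theorem}
\begin{proof}
Replacing $\alpha$ by its inverse if necessary, we may assume the hypothesis of Lemma~\ref{lem:squares}. Let $(k,n)$ be matched, so that we may take $\Delta_n=f^{-k}(\Delta)$. If a loop in $\Delta_n$ represents $s\in G$, then its image under $\varphi_n$ represents $\alpha_{k,n}(s)$, up to an inner automorphism that does not depend on the loop.

From now on $\pi$ and $\Gamma$ refer to $f$. Give each face $F$ of $\Delta_n$ two weights: the size $w(F)$ of $\partial F$ for the orbifold of $f$, and the size $w'(F)$ of $\varphi_n(\partial F)$ for that of $g$. Lemma~\ref{lem:squares}, applied to the identity of $G$ and to $\alpha$, bounds $\sum w(F)^2$ and $\sum w'(F)^2$. In particular the weights are bounded, and
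\begin{equation}\label{eq:CS}
\sum_Fw(F)w'(F)\le C.
\end{equation}

Let $\widetilde\Delta=\pi^{-1}(\Delta_n)\subset\D$. Choose a closed round disc $W_0\subset\D$ that meets $\widetilde\Delta$ for every $n$. Fix a finite generating set of $\Gamma$, and a closed round disc $W\subset\D$ that contains $W_0$ and its images under the generators. Each face $\widetilde F$ of $\widetilde\Delta$ lies over a face $F$, and its boundary is a concatenation of lifts of $\partial F$, which we call \emph{turns}. There is $M$, independent of $n$, such that:
\begin{enumerate}
\item at most $M$ turns over a given $F$ meet $W$;
\item any two points of $W\cap\partial\widetilde F$ are joined by an arc of $\partial\widetilde F$ contained in at most $M$ consecutive turns.
\end{enumerate}
Indeed, the turns over $F$ are $\Gamma$-translates of one another and have bounded diameter, so (1) follows from proper discontinuity. Consecutive turns of $\widetilde F$ differ by a generator $\tau$ of its stabilizer. If two of them, $\sigma$ and $\tau^i\sigma$, meet $W$, then both $\tau$ and $\tau^i$ belong to a finite subset of $\Gamma$ that does not depend on $n$. So $i$ can be chosen bounded, which gives (2).

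Choose $z,z'$ independently and uniformly in $W_0$. For each generator $s$, let $\gamma_s\subset W$ be the Euclidean broken line $[z,z']\cup[z',s(z)]$. A given subset of $W$ of diameter $r$ meets $\gamma_s$ with probability at most $Cr$. To see this, condition on $z'$, at distance $\rho$ from a fixed point of the set. The other end of either segment has bounded density, so the conditional probability is at most $Cr/\rho$; and $1/\rho$ is locally integrable in the plane.

By (2), the set $W\cap\partial\widetilde F$ has diameter at most $Mw(F)$. By (1) and \eqref{eq:CS}, the sum
\[\sum_s\ \sum_{\widetilde F\,:\ \partial\widetilde F\cap\gamma_s\ne\emptyset}w'(F)\]
therefore has bounded expectation. Fix $z\notin\widetilde\Delta$ and $z'$ for which it is at most $C$.

Let $\widetilde F_0$ be the face containing $z$, and choose $x\in W_0\cap\partial\widetilde F_0$. The line $\gamma_s$ is covered by finitely many closed faces. So there is a sequence of \emph{distinct} faces from $\widetilde F_0$ to $s\widetilde F_0$ in which consecutive boundaries share a point of $\gamma_s$. Following the arcs given by (2), we obtain a path in $\widetilde\Delta$ from $x$ to $s(x)$. Its projection is a loop in $\Delta_n$ at $\pi(x)$ that represents $s$. The image of this loop under $\varphi_n$ has size at most $M\sum w'(F)\le C$, the sum being over the faces of the sequence.

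These images are loops of bounded size at a common point of the compact set $E$. Lift that point to a fixed compact subset of $\D$. The loops then give deck transformations from a finite set that does not depend on $n$. Hence, up to a common conjugation, $\alpha_{k,n}$ sends the generators of $G$ into a fixed finite subset of $H$.
\end{proof}

\begin{corollary}\label{cor:equivalent}
If there are infinitely many matched pairs, then an iterate of $f$ is equivalent to an iterate of $g$.
\end{corollary}
\begin{proof}
Choose matched pairs $(k_1,n_1)$ and $(k_1+k,n_1+n)$, with $k,n\ge1$, that give the same class. For $\beta=\alpha_{k_1,n_1}$ the pair $(k,n)$ is matched, and $\beta_{k,n}=\beta$ up to an inner automorphism. Let $x\mapsto x'$ be the equivariant bijection $f^{-k}(t)\to g^{-n}(t')$, and fix $v\in f^{-k}(t)$. After changing the connecting path to $v'$, we have $\beta(s|_v)=\beta(s)|_{v'}$ for all $s\in G_v$.

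For each $x$ choose $r_x\in G$ with $r_x(v)=x$. Connect $t$ to $x$ by the path to $v$ followed by a lift of $r_x$, and do likewise for $x'$ with $\beta(r_x)$. Then $s|_x=(r_{s(x)}^{-1}sr_x)|_v$, and similarly in $H$. Hence $\beta(s)|_{x'}=\beta(s|_x)$ for all $s$ and $x$. By induction, $s$ and $\beta(s)$ act in the same way on words over this common alphabet. So $f^k$ and $g^n$ are equivalent.
\end{proof}

\section{Polynomials and rational maps}\label{ss:rational}
\subsection{Rigidity}
Let $f$ be non-exceptional and let $\alpha:\img f\to\img g$ be an isomorphism. By Theorem~\ref{th:branch}, $g$ is non-exceptional too, so we may use the notation of \S\ref{ss:iso}.

Let $k_n$ be the greatest $k$ such that $\QQ_n$ refines $\PP_k$. By recurrence, $\QQ_n$ induces on each cylinder of level $k_n$ a copy of one $G$-invariant partition $\RR_n$ of $X^\omega$, and $\RR_n$ does not refine $\PP_1$. By Corollary~\ref{cor:partitions}, \emph{the $\RR_n$ range over a finite set}.

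\begin{theorem}\label{th:poly}
Let $f$ be a non-exceptional post-critically finite polynomial, and let $g$ be a post-critically finite rational map. Then $\img f$ and $\img g$ are isomorphic as abstract groups if and only if $f^k$ and $g^n$ are equivalent for some $k,n\ge1$. In that case $f^k$ and $g^n$ are topologically conjugate on their Julia sets.
\end{theorem}
\begin{proof}
Equivalent iterates clearly give isomorphic groups. Conversely, we have $(\deg g)^n=(\deg f)^{k_n}|\RR_n|$, and $|\RR_n|$ takes some value twice. So $(\deg f)^{k_0}=(\deg g)^{n_0}$ for some $k_0,n_0\ge1$.

The loop around infinity is a level-transitive element $s$ of $\img f$. An invariant partition with $q$ parts must consist of the orbit closures of $s^q$, and so is determined by $q$. Hence all the pairs $(mk_0,mn_0)$ are matched, and Corollary~\ref{cor:equivalent} applies.
\end{proof}

\begin{theorem}\label{th:rational}
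Let $f$ and $g$ be post-critically finite rational maps, with $f$ non-exceptional, and suppose that $\img f$ and $\img g$ are isomorphic as abstract groups. Then there are $k,n\ge1$ and rational maps $A,B$ of degree at least one such that $f^k=A\circ B$ and $B\circ A$ is equivalent to $g^n$. In particular, $(\deg f)^k=(\deg g)^n$, and $B\circ A$ and $g^n$ are topologically conjugate on their Julia sets.
\end{theorem}
\begin{proof}
One partition $\RR$ occurs as $\RR_n$ for infinitely many $n$. Let $f^j=A\circ B_0$ be a corresponding factorization, with $j\ge1$. Choose an infinite set $I$ of such $n$ on which $k_n$ is constant modulo $j$, and put $n_0=\min I$.

Let $\tilde f=B_0\circ A$. Since $A\circ\tilde f^m\circ B_0=f^{j(m+1)}$, the critical values of $\tilde f^m$ lie in $A^{-1}(P_f)$. So $\tilde f$ is post-critically finite. For $n\in I$, the partition $\QQ_n$ corresponds to the left factor
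\[f^{k_n}\circ A=f^{k_{n_0}}\circ A\circ\tilde f^{\,m_n},\qquad m_n=(k_n-k_{n_0})/j.\]

A part $\Omega$ of $\QQ_{n_0}$ corresponds to a point $y\in(f^{k_{n_0}}\circ A)^{-1}(t)$, and is the boundary of the tree of $\tilde f$-preimages of $y$. Its stabilizer in $G$ is the image of the fundamental group of the complement of $(f^{k_{n_0}}\circ A)^{-1}(P_f)$, and therefore acts on $\Omega$ as $\img{\tilde f}$. On the other hand, $\Omega$ is a cylinder of the tree of $g$, so its stabilizer acts on it as $\img g$.

We thus get an isomorphism $\img{\tilde f}\to\img g$ for which $(m_n,n-n_0)$ is matched for every $n\in I$. The map $\tilde f$ is non-exceptional, as its group is not virtually abelian. By Corollary~\ref{cor:equivalent}, some $\tilde f^m$ is equivalent to an iterate of $g$. Put $B=B_0\circ f^{j(m-1)}$. Then $A\circ B=f^{jm}$ and $B\circ A=\tilde f^m$.
\end{proof}

If $J_f$ is the whole sphere, then Thurston's uniqueness theorem \cite{DH93} shows that $g^n$ is conjugate to $B\circ A$ by a M\"obius or anti-M\"obius transformation.

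\subsection{An example}\label{ss:example}
\begin{proposition}
There are non-exceptional rational maps $f_0,f_1,f_2$ of degree $16$, whose Julia sets are the sphere, such that:
\begin{enumerate}
\item $\img{f_1}\cong\img{f_2}$, but no iterate of $f_1$ is topologically conjugate to an iterate of $f_2$;
\item $f_1=A\circ B$ and $f_0=B\circ A$ for some $A,B$, but $\img{f_0}\not\cong\img{f_1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Q(z)=\bigl((z^2+1)/(z^2-1)\bigr)^2$. It is invariant under $z\mapsto-z$ and $z\mapsto1/z$. The map $z\mapsto Q(z)^4$ has critical points $\pm i$, $\pm1$ and $0,\infty$. Their local degrees are $8$, $8$ and $2$, and their values are $0$, $\infty$ and $1$, respectively.

Choose $p_1,p_2,p_3$ with $Q(p_j)=i^j$. Let $M$ be the M\"obius map sending $1,0,\infty$ to $p_1,p_2,p_3$, and put $f_0(z)=M(Q(z)^4)$. The points $p_j$ are not critical and are all mapped to $p_1$. So $P_{f_0}=\{p_1,p_2,p_3\}$, and $\nu=8$ at each of these points.

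Put $A_1(z)=z^2$ and $A_2(z)=z+1/z$. For $r=1,2$ we can write $f_0=B_r\circ A_r$, and we set $f_r=A_r\circ B_r$. The post-critical set of $f_r$ consists of the three points $A_r(p_j)$ and the two critical values of $A_r$. With five post-critical points, $f_r$ is non-exceptional. None of the three maps has a periodic critical point, so their Julia sets are the sphere.

Above each of the two points of $A_r^{-1}(t)$, the preimages under $f_r$ form a tree with the same boundary as the tree of $f_0$. So $\img{f_r}$ is a subgroup of $\img{f_0}\wr\Z/2\Z$. It permutes the two points, and their stabilizer projects onto each factor. The second $A_r$-preimage of $A_r(p_j)$ is not in $P_{f_0}$, since $Q$ is injective on $P_{f_0}$. A loop around $A_r(p_j)$ therefore acts as a peripheral element at $p_j$ in one factor, and trivially in the other. The conjugates of these elements generate both factors. Hence
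\[\img{f_1}\cong\img{f_0}\wr\Z/2\Z\cong\img{f_2}.\]

The map $B_1$ is unramified at $0$ and $\infty$, and it follows that no post-critical point of $f_1$ is critical. The post-critical point $2$ of $f_2$ is critical, since $\deg_2B_2=4$. This distinction persists under iteration and is topological, which proves (1).

Finally, $\img{f_0}$ is generated by finitely many torsion elements, so its abelianization is finite. That of $\img{f_0}\wr\Z/2\Z$ is twice as large. This proves (2).
\end{proof}

\section{Kneading sequences}\label{ss:kneading}
\subsection{Review of Hubbard trees}
We use the following facts from \cite{DH84,BKS}. Let $f(z)=z^2+c$ be post-critically finite, and put $c_i=f^i(0)$. Any two of the $c_i$ are joined in the filled Julia set by a unique \emph{regulated arc}, one that crosses bounded Fatou components only along internal rays. The kneading sequence $x_1x_2\ldots$ used in \cite{BN}, normalized so that the critical value has the symbol $1$, can be described as follows. We have $x_i=*$ if $c_i=0$. Otherwise $x_i=0$ if the regulated arc from $c_1$ to $c_i$ contains $0$, and $x_i=1$ if it does not.

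If $0$ is strictly pre-periodic, then $J_f$ is a dendrite containing $0$, and all its arcs are regulated.

If $0$ is periodic, let $U_i$ be the Fatou component of $c_i$. The Jordan curves in $J_f$ are exactly the boundaries of the bounded Fatou components. Each component of $J_f\setminus\partial U_0$ has a single boundary point on $\partial U_0$, and collapsing it to that point defines a retraction $\rho:J_f\to\partial U_0$. For $U_i\ne U_0$, the set $\rho(\partial U_i)$ is a point. The regulated arc from $c_1$ to $c_i$ then contains $0$ if and only if $\rho(\partial U_1)\ne\rho(\partial U_i)$.

\subsection{Classification of the groups of quadratic polynomials}
\begin{theorem}\label{th:quadratic}
Two post-critically finite quadratic polynomials have iterated monodromy groups that are isomorphic as abstract groups if and only if they have the same kneading sequence.
\end{theorem}

The ``if'' part is the main theorem of \cite{BN}. For the converse, let $f$ and $g$ be of the form $z^2+c$ and have isomorphic groups. The exceptional maps are $z^2$ and $z^2-2$, whose groups are $\Z$ and the infinite dihedral group. By Theorem~\ref{th:branch}, no other quadratic polynomial has either of these groups. So we may assume that $f$ and $g$ are non-exceptional. By Theorem~\ref{th:poly}, $f^k$ and $g^k$ are equivalent for some $k$. Let $h:J_f\to J_g$ be the resulting conjugacy.

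\begin{lemma}\label{lem:hj}
There are homeomorphisms $h_j:J_f\to J_g$, for $j\ge0$, such that
\[h_0=h,\qquad h_{j+k}=h_j,\qquad h_{j+1}\circ f=g\circ h_j,\qquad h_j(-z)=-h_j(z).\]
\end{lemma}
\begin{proof}
Consider the words of length $m$ over the common alphabet of $2^k$ letters. For $j\le km$, the fibres of $f^j\circ\Lambda_f$ and of $g^j\circ\Lambda_g$ form invariant partitions of these words with the same number of parts. As in the proof of Theorem~\ref{th:poly}, the two partitions coincide.

Let $z,z'\in J_f$ satisfy $f^j(z)=f^j(z')$. The sets $f^{-n}(t)$ converge to $J_f$, and $f^j$ is open. So $z$ and $z'$ are limits of points $\Lambda_f(u_m)$ and $\Lambda_f(u_m')$ with equal images under $f^j$, where $|u_m|=|u_m'|=m$. By \eqref{eq:coding}, we get $g^j(h(z))=g^j(h(z'))$. The converse holds by symmetry.

Hence there are homeomorphisms $h_j$ with $h_j\circ f^j=g^j\circ h$. The first three identities follow at once. The last holds because $h_j$ carries the fibres of $f$ to those of $g$.
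\end{proof}

We now finish the proof of Theorem~\ref{th:quadratic}, marking with a prime the objects attached to $g$.

\begin{proof}[Proof in the pre-periodic case]
The point $0\in J_f$ is the only fixed point of $z\mapsto-z$. So $h_j(0)=0$ for all $j$, and the critical point of $g$ is strictly pre-periodic too. Then
\[h(c_i)=h_{ik}(f^i(0))=g^i(h_{ik-i}(0))=c_i'.\]
Thus $h$ fixes $0$ and maps the arc from $c_1$ to $c_i$ onto the arc from $c_1'$ to $c_i'$. The kneading sequences agree.
\end{proof}

\begin{proof}[Proof in the periodic case]
By the previous case, the critical point of $g$ is periodic too. The curve $\partial U_0$ is the only Jordan curve in $J_f$ that is invariant under $z\mapsto-z$. So $h_j(\partial U_0)=\partial U_0'$ for all $j$, and the same computation gives $h(\partial U_i)=\partial U_i'$ for all $i$. In particular, the symbols $*$ occur in the same places. The retraction $\rho$ is defined topologically, so $h\circ\rho=\rho'\circ h$, and the other symbols agree as well.
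\end{proof}

\end{document}
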